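# Exponentially Long Stability of Zakharov–Kuznetsov Solitons in the Euler–Poisson System

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Euler–Poisson system for ions in a constant magnetic field, at any ion temperature $T\ge0$. The Zakharov–Kuznetsov equation is known to describe its waves of amplitude $\varepsilon$ for times of order $\varepsilon^{-3/2}$. We prove that the Zakharov–Kuznetsov soliton persists in the full system for times of order $\exp(\gamma/\sqrt\varepsilon)$. An open set of data generates classical solutions that stay exponentially close to a travelling soliton for this long. On the same time scale, the soliton is orbitally stable under perturbations carrying a fixed small fraction of its energy. Stability holds among all entropy solutions obeying a sup-norm bound independent of $\varepsilon$.

## 1. Introduction

Ion-acoustic waves in a uniformly magnetized plasma are governed by the Euler–Poisson (EP) system

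$$
\begin{cases}
\partial_tn+\nabla\cdot(nu)=0,\\
\partial_tu+u\cdot\nabla u+T\nabla\log n+a\,e_1\times u=-\nabla\phi,\\
\Delta\phi=e^\phi-n,
\end{cases}\qquad x\in\mathbb R^3. \tag{1.1}
$$

The unknowns are the ion density $n$, the ion velocity $u$ and the potential $\phi$. The ion temperature $T\ge0$ and the field strength $a>0$ are fixed. The sound speed is $V=\sqrt{1+T}$.

Zakharov and Kuznetsov [28] derived their equation (ZKE) from (1.1) and used it to predict that a magnetized plasma carries stable solitons localized in all three directions. The derivation was justified by Pu [25] and by Lannes, Linares and Saut [19]; see also [13] for the KdV limit and [14] for kinetic ions. These theorems concern times $t=O(\varepsilon^{-3/2})$, during which a soliton gains only a bounded number of its own widths on a sound wave. For the ZKE itself, orbital stability is due to de Bouard [5]. Asymptotic stability is proved in [6, 10], using numerically verified spectral properties.

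Much less is known for the EP system. Without a magnetic field there are no localized irrotational solitary waves [3], and small irrotational solutions disperse [9, 12]. Small one-dimensional solitary waves are linearly stable [4, 15], and they are asymptotically stable if orbital stability is assumed [2]. Planar waves are stable under localized irrotational perturbations in $\mathbb R^3$ [26]. We know of no earlier stability theorem for fully localized multidimensional waves.

This paper establishes the prediction of [28] for (1.1) on an exponentially long time scale. The two main results are as follows.

* The soliton is orbitally stable in the energy norm for times $\exp(\gamma/\sqrt\varepsilon)$, among entropy solutions satisfying the $\varepsilon$-independent bound (2.7). The perturbation need not be smooth, localized or well prepared (Theorem 2.1).
* For an open set of smooth data no a priori bound is needed. The solution remains classical and follows the soliton for an exponentially long time (Theorem 2.2).

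Section 2 introduces the solitary profiles and the remainder system and states the theorems. They are proved in Sections 3 and 4. Appendix A constructs the profiles and derives the energy identity. Appendix B treats the linearized ZKE, without numerical input.

We write $\kappa=\sqrt\varepsilon$ and $\Delta_\perp=\partial_2^2+\partial_3^2$. The $L^2$ norm and pairing are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and $L^2_\alpha=L^2(e^{2\alpha y_1}dy)$. Constants may depend on $T$ and $a$, but never on $\varepsilon$.

## 2. Formal derivation and the main results

### 2.1. Solitary profiles

Put $y=\kappa(x-Vte_1)$ and $\tau=\kappa^3t$. The ansatz $(n,u,\phi)\approx(1,0,0)+\varepsilon\rho(\tau,y)(1,Ve_1,1)$ leads to the ZKE

$$2V\partial_\tau\rho+\partial_1(\Delta_a\rho+V^2\rho^2)=0,\qquad \Delta_a=\Delta+V^4a^{-2}\Delta_\perp. \tag{2.1}$$

Its solitons have profiles $Q_\lambda(y)=\lambda Q(\sqrt\lambda y)$, where $Q-\Delta_aQ=V^2Q^2$. After a dilation of $y_\perp$, $V^2Q$ is the positive radial ground state.

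By [18, 27], the operator $L=1-\Delta_a-2V^2Q$ has Morse index one, and its kernel is spanned by $q_j=\partial_jQ$, $j=1,2,3$. Let $q_0=\partial_\lambda Q_\lambda|_{\lambda=1}$. Since $\|Q_\lambda\|^2=\lambda^{1/2}\|Q\|^2$,

$$Lq_0=-Q,\qquad \langle q_0,Q\rangle>0. \tag{2.2}$$

A profile $(N,U,\Phi)$ is a travelling wave of (1.1) with velocity $ce_1$ if

$$\frac ca\operatorname{curl}U+NU=c(N-1)e_1,\qquad cU_1=\tfrac12|U|^2+T\log N+\Phi,\qquad \Delta\Phi=e^\Phi-N. \tag{2.3}$$

Indeed, the divergence of the first equation is the continuity equation. The first equation also makes $\operatorname{curl}U+ae_1$ parallel to $U-ce_1$, so the momentum equation follows from

$$(U-ce_1)\cdot\nabla U+ae_1\times U=(\operatorname{curl}U+ae_1)\times(U-ce_1)+\nabla(\tfrac12|U|^2-cU_1). \tag{2.4}$$

The operator $1+\frac ca\operatorname{curl}$ is singular at frequency $a/c$. This reflects a resonance of every travelling wave with ion-cyclotron waves. As in the theory of generalized solitary waves [20], we therefore solve (2.3) up to an exponentially small error.

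**Proposition 2.1.** *There are $\lambda_0,\beta,\gamma_0>0$ with the following property. Let $\kappa$ be small, $|\lambda-1|\le\lambda_0$, and*

$$c_\lambda=\sqrt{V^2+\kappa^2\lambda},\qquad \varrho=e^{-\gamma_0/\kappa}.$$

*There is a profile $S_\lambda=(N,U,\Phi)$, smooth in $(\lambda,x)$, satisfying $\Delta\Phi=e^\Phi-N$ and*

$$S_\lambda(x)=(1,0,0)+\kappa^2Q_\lambda(\kappa x)(1,Ve_1,1)+\kappa^3\widetilde S_\lambda(\kappa x). \tag{2.5}$$

*The wave $S_\lambda(x-c_\lambda te_1)$ solves the first two equations of (1.1) with errors $\kappa^6\varrho f_\lambda(\kappa(x-c_\lambda te_1))$. The functions $Q_\lambda,\widetilde S_\lambda,f_\lambda$ and each of their derivatives in $(\lambda,y)$ are $O(e^{-\beta|y|})$, uniformly in $\kappa$.*

The linear information we need says that the four neutral modes of the soliton can be removed by a compactly supported feedback.

**Proposition 2.2.** *For $0<\alpha<1$ there are real $p_0,\dots,p_3\in C_c^\infty(\mathbb R^3)$ such that*

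$$\mathcal Mz=\frac1{2V}\partial_1Lz-\sum_{j=0}^3\langle z,p_j\rangle q_j \tag{2.6}$$

*generates an exponentially decaying semigroup on $L^2_\alpha$.*

### 2.2. Remainder system

We consider solutions satisfying

$$|u|+|\phi|+|\nabla\phi|+T|n-1|\le\eta_0, \tag{2.7}$$

where $\eta_0$ is small but **independent of $\varepsilon$**. Set

$$\mathsf e=\tfrac12n|u|^2+T(n\log n-n+1),\qquad \mathsf q=(\tfrac12n|u|^2+Tn\log n)u.$$

We call $W=(n,u,\phi)$ *admissible* on $[0,t_*]$ if (2.7) and the following conditions hold.

* We have $n\ge0$, $\sqrt n\,u\in L^\infty_tL^2$ and $\phi\in L^\infty_tH^2$. The pair $(n-1,nu)$ is weakly continuous in $L^2$.
* System (1.1), written for $(n,nu)$, holds in distributions.
* For every $t$ and every bounded Lipschitz $\Theta\ge0$,

$$\int\Theta\mathsf e\,\Big|_0^t\le\int_0^t\!\!\int\big(\mathsf e\,\partial_t\Theta+\mathsf q\cdot\nabla\Theta-\Theta\,nu\cdot\nabla\phi\big). \tag{2.8}$$

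This is the usual entropy inequality, and it is an equality for classical solutions. Since $\partial_tn\in L^\infty_tH^{-1}$, monotonicity of the Poisson equation gives $\partial_t\phi\in L^\infty_tH^1$.

Given $C^1$ functions $\lambda(t)$ and $X(t)$, let $S=(N,U,\Phi)=S_{\lambda(t)}(x-X(t))$. Its errors are

$$R_0=\partial_tN+\nabla\cdot(NU),\qquad R_1=\partial_tU+U\cdot\nabla U+\nabla(T\log N+\Phi)+ae_1\times U. \tag{2.9}$$

The remainders are

$$r=n-N,\quad v=u-U,\quad \psi=\phi-\Phi,\quad \ell=\log(n/N),\quad j=nu-NU=nv+rU.$$

If $T=0$, terms with a factor $T$ are omitted. We have

$$\partial_tr+\nabla\cdot j=-R_0,\qquad r=e^\Phi(e^\psi-1)-\Delta\psi, \tag{2.10}$$

and, for classical solutions with $n>0$,

$$
\begin{aligned}
(\partial_t+u\cdot\nabla)\ell+\nabla\cdot v&=-v\cdot\nabla\log N-R_0/N,\\
(\partial_t+u\cdot\nabla)v+\nabla(T\ell+\psi)+ae_1\times v&=-v\cdot\nabla U-R_1.
\end{aligned} \tag{2.11}
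$$

With $g(s)=se^s-e^s+1$, define the relative energy, flux and source by

$$
\begin{aligned}
\mathcal E&=\mathcal E_i+\tfrac12|\nabla\psi|^2+e^\Phi g(\psi),\qquad \mathcal E_i=\tfrac12n|v|^2+TNg(\ell),\\
\mathcal F&=U\mathcal E_i+\tfrac12n|v|^2v+(T\ell+\psi)nv-\psi\nabla\psi_t,\\
\mathcal S&=-nv\otimes v:\nabla U-\psi\nabla\cdot(rU)-\Phi_te^\Phi(e^\psi-1-\psi)-nv\cdot R_1-(Tr/N+\psi)R_0.
\end{aligned}
$$

**Proposition 2.3.** *An admissible solution satisfies*

$$\partial_t\mathcal E+\nabla\cdot\mathcal F-\mathcal S=\partial_t\mathsf e+\nabla\cdot\mathsf q+nu\cdot\nabla\phi \tag{2.12}$$

*in distributions. Consequently, for $\Theta$ as in (2.8),*

$$\int\Theta\mathcal E\,\Big|_0^t\le\int_0^t\!\!\int\big(\mathcal E\,\partial_t\Theta+\mathcal F\cdot\nabla\Theta+\Theta\mathcal S\big). \tag{2.13}$$

### 2.3. Main results

The energy distance is

$$\operatorname{dist}(W,S)^2=\|\sqrt n\,(u-U)\|^2+T\|n-N\|^2+\|\phi-\Phi\|_{H^1}^2.$$

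It is comparable to $\int\mathcal E$. The soliton itself lies at distance comparable to $\varepsilon^{1/4}$ from the state of rest.

**Theorem 2.1.** *Let $T\ge0$ and $a>0$. There are $\eta_0,\delta_0,\varepsilon_0,C>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$ and $0<\delta\le\delta_0$. Suppose that $W$ is admissible on $[0,t_*]$ and*

$$\operatorname{dist}(W(0),S_1)\le\delta\varepsilon^{1/4},\qquad t_*\le\delta^2e^{2\gamma_0/\sqrt\varepsilon}.$$

*Then there are $C^1$ functions $\lambda,X$, with $\lambda(0)=1$ and $X(0)=0$, such that on $[0,t_*]$*

$$\varepsilon^{-1/4}\operatorname{dist}\big(W(t),S_{\lambda(t)}(\cdot-X(t))\big)+|\lambda(t)-1|+\varepsilon^{-1}|\dot X(t)-c_1e_1|\le C\delta. \tag{2.14}$$

*Moreover, the perturbation satisfies the local energy decay estimate*

$$\varepsilon\int_0^{t_*}\!\!\int e^{-\beta\sqrt\varepsilon|x-X(t)|}\,\mathcal E\,dx\,dt\le C\delta^2. \tag{2.15}$$

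Let $Z=(1,0,0)+\varepsilon Q(\sqrt\varepsilon x)(1,Ve_1,1)$ be the uncorrected ZK soliton. The theorem, the expansion (2.5) and inequality (3.7) below give the following.

**Corollary 2.1.** *Let $\delta$ and $\varepsilon$ be small. If $W$ is admissible on $[0,t_*]$, with $t_*\le e^{\gamma_0/\sqrt\varepsilon}$ and $\operatorname{dist}(W(0),Z)\le\delta\varepsilon^{1/4}$, then*

$$\sup_{t\le t_*}\ \inf_{X\in\mathbb R^3}\operatorname{dist}(W(t),Z(\cdot-X))\le C(\delta+\sqrt\varepsilon)\,\varepsilon^{1/4}.$$

For classical solutions we use the norms

$$|\!|\!|W-S|\!|\!|_s=\|u-U\|_{H^s}+\|n-N\|_{H^{s-1}}+\sqrt T\,\|n-N\|_{H^s}.$$

**Theorem 2.2.** *Let $T\ge0$, $a>0$, and let $\varepsilon$ be small. Suppose that*

$$|\!|\!|W(0)-S_1|\!|\!|_4\le\delta,\qquad e^{-\gamma_0/(2\sqrt\varepsilon)}\le\delta\le\varepsilon.$$

*Then the classical solution of (1.1) exists on $[0,\delta^{-1/6}]$ and satisfies*

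$$|\!|\!|W(t)-S_1(\cdot-c_1te_1)|\!|\!|_4\le C\delta^{1/3}.$$

*In particular, an open set of data gives classical solutions that stay exponentially close to the travelling soliton up to time $\exp(\gamma_0/(12\sqrt\varepsilon))$.*

**Remark 2.1.** In Theorem 2.1, the existence of $W$ and the bound (2.7) are hypotheses. They allow shocks and perturbations whose height exceeds that of the soliton by a factor of order $\varepsilon^{-1}$. When $T=0$, they also allow unbounded density. Theorem 2.2 verifies these hypotheses for its data. We expect cyclotron radiation to erode the soliton eventually, but we prove no upper bound on its lifetime.

The proof of Theorem 2.1 has two parts. Since the soliton is supersonic, a weighted relative energy in the sense of Dafermos [7] is dissipated, up to a term localized at the soliton. Only finitely many weak moments of $\psi$ contribute significantly to that term, and they are estimated by duality with the linearized ZKE. The magnetic force does no work, so cyclotron waves need no separate analysis.

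Exponential weights and monotonicity go back to Pego and Weinstein [24] and to Martel and Merle [21]. Their use for supersonic waves without a coercive conserved functional follows [11, 22, 23]. A virial inequality for the one-dimensional EP system with $T>0$ appears in [2].

## 3. Proof of Theorem 2.1

From now on,

$$y=\kappa(x-X(t)),\qquad \tau=\kappa^3t,\qquad z(\tau,y)=\kappa^{-2}\psi(t,x),\qquad \chi=e^{-\beta|y|}.$$

Norms and pairings of $z$ are taken in $y$; those of the unscaled unknowns are taken in $x$.

Let $0<\alpha\le\min(\beta/6,1/2)$, and take $p_j$ from Proposition 2.2. We define the modulation by the ordinary differential equations

$$\frac{d\lambda}{d\tau}=m_0,\qquad \frac{dX}{dt}=c_\lambda e_1-\kappa^2(m_1,m_2,m_3),\qquad m_j=\langle z,p_j\rangle, \tag{3.1}$$

with initial value $(1,0)$. The right sides are continuous in time and locally Lipschitz in $(\lambda,X)$.

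For $A\ge0$, to be chosen later, set

$$\zeta(y_1)=\frac{e^{\alpha y_1}}{1+e^{2\alpha(y_1-A)}},\qquad \Psi(y_1)=2\alpha\int_{-\infty}^{y_1}\zeta^2.$$

Then $\zeta\ge\frac12e^{\alpha y_1}$ for $y_1\le A$, and

$$|\zeta'|\le\alpha\zeta,\quad |\zeta''|\le\alpha^2\zeta,\quad \tfrac12e^{-\alpha|y_1|}\le\zeta\le e^{\alpha y_1},\quad \Psi\le\min(e^{2\alpha y_1},e^{2\alpha A}). \tag{3.2}$$

With $w=v-V^{-1}(T\ell+\psi)e_1$, define

$$
\begin{gathered}
E=\kappa^{-1}\int\mathcal E\,dx,\qquad E_{\rm loc}=\kappa^{-1}\int e^{-4\alpha|y|}\mathcal E\,dx,\\
\mathcal D=\int\zeta^2\big(\kappa^2\mathcal E+n|w|^2+|\nabla\psi|^2+T(\ell-\psi)^2\big)dx,\qquad D=\kappa^{-3}\mathcal D.
\end{gathered} \tag{3.3}
$$

Note that $E_{\rm loc}\le\min(E,4D)$ and $\|\zeta z\|^2+\|\zeta\nabla_yz\|^2\le CD$.

We work on an interval $[0,\tau_1]$ on which

$$B(\tau):=|\lambda-1|^2+\|z\|^2+E(0)+\int_0^\tau(E_{\rm loc}+\varrho^2)\le\delta_1^2. \tag{3.4}$$

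The function $B$ is continuous. The parameters are fixed in this order: $\alpha$ and $\eta_0$, then $A$, then $\delta_1\le\min(\eta_0,\lambda_0)$, and finally $\delta_0$ and $\kappa\le\delta_1$. Constants $C_0$ depend only on $T$ and $a$. Constants $C$ may also depend on $\alpha$ and the $p_j$. Until the final step, no constant depends on $A$ or $\delta_1$.

We have $|m|\le C\min(\delta_1,E_{\rm loc}^{1/2})$. For small $\delta_1$, Proposition 2.1 and (3.1) give

$$\dot X_1-V\ge\frac{\kappa^2}{4V},\qquad |\Phi_t|\le C_0\kappa^3\chi, \tag{3.5}$$

$$\kappa^{-5}(R_0,R_1)=(1,Ve_1)\sum_{j=0}^3m_jq_j+O\big((\delta_1|m|+\kappa\varrho)\chi\big). \tag{3.6}$$

Expansion (3.6) may be differentiated in $y$. Finally, integrating $n-1=e^\phi-1-\Delta\phi$ by parts and using (2.7), we get

$$\Big|\int(n-1)f^2\Big|\le C_0\eta_0\|f\|_{H^1}^2,\qquad \|nf\|_{H^{-1}}\le C_0\|\sqrt n f\|. \tag{3.7}$$

The second inequality follows from the first by duality.

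**Lemma 3.1.** *Under (3.4),*

$$\int\zeta^2\big(n|v|^3+T|\ell|^3+|\psi|^3\big)\le C_0\eta_0\mathcal D. \tag{3.8}$$

*Proof.* We have $\|\psi\|\le\kappa^{1/2}\delta_1$ and $\kappa\|\zeta\psi\|+\|\nabla(\zeta\psi)\|\le C_0\mathcal D^{1/2}$. By the Gagliardo–Nirenberg inequality,

$$\int\zeta^2|\psi|^3\le\|\psi\|\,\|\zeta\psi\|_{L^4}^2\le C_0\|\psi\|\,\|\zeta\psi\|^{1/2}\|\nabla(\zeta\psi)\|^{3/2}\le C_0\delta_1\mathcal D.$$

Applying (3.7) to $\zeta|\psi|^{3/2}$ gives $\int\zeta^2n|\psi|^3\le C_0\eta_0\mathcal D$. To conclude, write $\ell=\psi+(\ell-\psi)$, express $v$ through $w$, and use $|w|+T|\ell-\psi|\le C_0\eta_0$. ∎

**Lemma 3.2.** *Let $K=(1-\Delta)^{-1}$. Under (3.4),*

$$j=nw+V^{-1}(V^2-T\Delta)\psi\,e_1+G_0+\nabla\cdot G_1,\qquad \|\zeta G_0\|+\|\zeta G_1\|\le C_0\eta_0\mathcal D^{1/2}, \tag{3.9}$$

$$\big\|\zeta\psi_t+K\nabla\cdot(\zeta nw)+V^{-1}(T+K)(\zeta\partial_1\psi)\big\|\le C_0\big(\eta_0\mathcal D^{1/2}+\|\zeta R_0\|\big). \tag{3.10}$$

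*In particular, $\|\zeta\psi_t\|\le C_0(\mathcal D^{1/2}+\|\zeta R_0\|)$.*

*Proof.* By (2.10), $r=\psi-\Delta\psi+h$ with $|h|\le C_0(\psi^2+\kappa^2|\psi|)$. The remainder in (3.9) equals

$$V^{-1}\{T(n\ell-r)+Th+(n-1)\psi\}e_1+rU.$$

Here $n\ell-r=Ng(\ell)$, and

$$
\begin{aligned}
(n-1)\psi&=(e^\phi-1)\psi+\nabla\phi\cdot\nabla\psi-\nabla\cdot(\psi\nabla\phi),\\
rU_k&=(\psi+h)U_k+\nabla\psi\cdot\nabla U_k-\nabla\cdot(U_k\nabla\psi).
\end{aligned}
$$

Since $\phi=\Phi+\psi$, we can take

$$|G_0|+|G_1|\le C_0(T\ell^2+\psi^2+\kappa^2|\psi|+\eta_0|\nabla\psi|).$$

Now (3.9) follows from (2.7) and (3.8).

Next, differentiate the Poisson equation in (2.10):

$$(1-\Delta)\psi_t=-\nabla\cdot j-R_0-(e^\phi-1)\psi_t-\Phi_te^\Phi(e^\psi-1).$$

Insert (3.9), multiply by $\zeta$, and move $\zeta$ inside the derivatives. By (3.2) and (3.7), the commutators are bounded in $H^{-2}$ by $C_0\kappa(\mathcal D^{1/2}+\|\zeta\psi_t\|)$. Apply $K$ and use $K(V^2-T\Delta)=T+K$. This gives (3.10) with the extra term $C_0\eta_0\|\zeta\psi_t\|$ on the right. The second and third terms on the left of (3.10) have norm at most $C_0\mathcal D^{1/2}$, so the extra term can be absorbed. ∎

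**Proposition 3.1.** *If $\alpha$ and $\eta_0$ are small, then under (3.4),*

$$E(\tau)\le E(0)+C\int_0^\tau(E_{\rm loc}+\varrho^2), \tag{3.11}$$

$$\int_0^\tau D\le Ce^{2\alpha A}E(0)+C\int_0^\tau(E_{\rm loc}+\varrho^2). \tag{3.12}$$

*Proof.* We apply (2.13) with $\Theta=1$ and with $\Theta=\Psi(y_1)$.

*Estimate of the source.* We claim that in both cases

$$\Big|\int\Theta\mathcal S\Big|\le C\kappa^4(E_{\rm loc}+\varrho^2). \tag{3.13}$$

Since $\Theta\chi\le e^{-4\alpha|y|}$, this is immediate for the first and third terms of $\mathcal S$.

The second term contributes $\int r\Theta U\cdot\nabla\psi+\int r\psi\,U\cdot\nabla\Theta$. We have

$$r\nabla\psi=e^\Phi\nabla(e^\psi-1-\psi)-\nabla\cdot\big(\nabla\psi\otimes\nabla\psi-\tfrac12|\nabla\psi|^2I\big).$$

Use this identity in the first integral and (2.10) in the second, and integrate by parts. Both are bounded by $C\kappa^3\int e^{-4\alpha|y|}(\psi^2+|\nabla\psi|^2)$.

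By (3.7), $\int(1+n)e^{-4\alpha|y|}dx\le C\kappa^{-3}$. Hence (3.6) and the Cauchy–Schwarz inequality bound the last two terms by $C\kappa^4(|m|+\varrho)E_{\rm loc}^{1/2}$. This proves (3.13), and with it (3.11).

For $\Theta=\Psi$, the other terms in (2.13) equal $-2\alpha\kappa(I_1+I_2+I_3)$, where

$$
\begin{gathered}
I_1=\int\zeta^2\big((\dot X_1-V)\mathcal E-U_1\mathcal E_i-\tfrac12n|v|^2v_1\big),\\
I_2=\int\zeta^2\big(V\mathcal E-(T\ell+\psi)nv_1\big),\qquad I_3=\int\zeta^2\psi\,\partial_1\psi_t.
\end{gathered}
$$

*Estimate of $I_1$.* By (3.5) and (3.8),

$$I_1\ge\frac{\kappa^2}{4V}\int\zeta^2\mathcal E-C_0\eta_0\mathcal D-C\kappa^3E_{\rm loc}.$$

*Estimate of $I_2$.* Complete the square in $v$, and use $g(s)=s^2/2+O(|s|^3)$ together with

$$V^2(T\ell^2+\psi^2)-(T\ell+\psi)^2=T(\ell-\psi)^2.$$

The factor multiplying $\zeta^2$ becomes

$$\frac V2\big(n|w|^2+|\nabla\psi|^2\big)+\frac{T(\ell-\psi)^2}{2V}-\frac{(n-1)(T\ell+\psi)^2}{2V}+O\big(T|\ell|^3+|\psi|^3+\kappa^2\chi\mathcal E\big).$$

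If $T>0$, then $|n-1|\le C_0(|\ell|+\kappa^2\chi)$, so the third term belongs to the error. If $T=0$, we write

$$\int\zeta^2(n-1)\psi^2=\int\zeta^2\big(N-1+e^\Phi(e^\psi-1)\big)\psi^2+\int\nabla\psi\cdot\nabla(\zeta^2\psi^2).$$

The last integral is at most $C_0\eta_0\mathcal D$ in absolute value. In either case (3.8) yields

$$I_2\ge\int\zeta^2\Big(\frac12n|w|^2+\frac12|\nabla\psi|^2+\frac{T(\ell-\psi)^2}{2V}\Big)-C_0\eta_0\mathcal D-C\kappa^3E_{\rm loc}.$$

*Estimate of $I_3$.* With $f=\zeta\partial_1\psi$,

$$I_3=-\langle f,\zeta\psi_t\rangle-2\langle\psi\,\partial_{x_1}\zeta,\zeta\psi_t\rangle.$$

We insert (3.10) and use $T+K\ge0$ and $\|\psi\,\partial_{x_1}\zeta\|\le C_0\alpha\mathcal D^{1/2}$. Since $\|\zeta R_0\|^2\le C\kappa^7(E_{\rm loc}+\varrho^2)$, we obtain

$$I_3\ge-\int\zeta nw\cdot\nabla Kf-C_0(\alpha+\eta_0)\mathcal D-C\kappa^3(E_{\rm loc}+\varrho^2).$$

Now $\|\nabla Kf\|\le\frac12\|f\|$ and $\|\nabla Kf\|_{H^1}\le\|f\|$. By (3.7),

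$$\Big|\int\zeta nw\cdot\nabla Kf\Big|\le\big(\tfrac14+C_0\eta_0\big)\int\zeta^2\big(n|w|^2+|\nabla\psi|^2\big).$$

Adding the three estimates gives

$$I_1+I_2+I_3\ge\Big(\frac1{4V}-C_0(\alpha+\eta_0)\Big)\mathcal D-C\kappa^3(E_{\rm loc}+\varrho^2).$$

Fix $\alpha$ and $\eta_0$ so that the coefficient of $\mathcal D$ is at least $1/(8V)$. Then (2.13) and (3.13) give (3.12). ∎

In particular, $E\le C\delta_1^2$. It remains to control $E_{\rm loc}$.

For a time-dependent distribution $h$ in $y$, we write $h=\mathcal O(s)$ if

$$|\langle h(\tau),\varphi\rangle|\le C_R\,s\,\big(D(\tau)^{1/2}+\varrho\big)\|\varphi\|_{C^k}\qquad\text{whenever }\operatorname{supp}\varphi\subset\{|y|\le R\},$$

for some fixed $k$. This notation is preserved by differentiation in $y$.

**Lemma 3.3.** *Under (3.4),*

$$\partial_\tau(z+h_1)=\mathcal Mz+h_2,\qquad h_1,h_2=\mathcal O(\delta_1). \tag{3.14}$$

*Proof.* The Poisson equation puts the momentum equation in the form

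$$\partial_t(nu)+V^2\nabla n+\nabla\Delta\phi+ae_1\times nu+\nabla\cdot\Pi(W)=0,$$

where $\Pi(W)=nu\otimes u-\nabla\phi\otimes\nabla\phi+\frac12|\nabla\phi|^2I$. The profile $S$ satisfies the same equation with right side $NR_1+UR_0$. Set

$$\mathsf r=\kappa^{-2}r,\quad \mathsf j=\kappa^{-2}j,\quad \mathsf p=\kappa^{-4}(\Pi(W)-\Pi(S)),\quad (F_0,F)=\kappa^{-5}(R_0,NR_1+UR_0),$$

and $\mathcal T=\partial_\tau-\kappa^{-2}(\dot X-Ve_1)\cdot\nabla_y$. In the variables $(\tau,y)$,

$$
\begin{aligned}
&(\kappa^2\mathcal T-V\partial_1)\mathsf r+\nabla\cdot\mathsf j+\kappa^2F_0=0,\\
&(\kappa^2\mathcal T-V\partial_1)\mathsf j+V^2\nabla\mathsf r+\frac a\kappa e_1\times\mathsf j+\kappa^2(\nabla\Delta z+\nabla\cdot\mathsf p+F)=0.
\end{aligned} \tag{3.15}
$$

If $\|\zeta G\|_{L^2_x}\le C\mathcal D^{1/2}$, scaling shows that $\kappa^{-2}G=\mathcal O(\kappa)$. By (3.7), also $\kappa^{-2}nw=\mathcal O(\kappa)$. Lemma 3.2 and its proof therefore give

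$$z=\mathcal O(1),\qquad \mathsf r=z+\mathcal O(\kappa),\qquad \mathsf j=Vze_1+\mathcal O(\kappa).$$

For the stress we use

$$nu\otimes u-NU\otimes U=nv\otimes v+j\otimes U+U\otimes j-rU\otimes U.$$

The terms of $\mathsf p$ quadratic in $v$ or $\nabla\psi$ are bounded in $L^1_{\rm loc}(dy)$ by $CE_{\rm loc}\le C\delta_1D^{1/2}$. Together with (2.5) and (3.6), this yields

$$\mathsf p=2V^2Qz\,e_1\otimes e_1+\mathcal O(\delta_1),\qquad (F_0,F)=(1,Ve_1)\sum m_jq_j+\mathcal O(\delta_1).$$

Let $\mathsf d=\partial_2\mathsf j_2+\partial_3\mathsf j_3$ and $\mathsf o=\partial_2\mathsf j_3-\partial_3\mathsf j_2$. Both are $\mathcal O(\kappa)$. The transverse curl and divergence of the second equation of (3.15) give

$$\mathsf d=\frac\kappa a(V\partial_1-\kappa^2\mathcal T)\mathsf o+\mathcal O(\kappa^3),\qquad
\mathsf o=\frac\kappa a\big(V^2\Delta_\perp\mathsf r-V\partial_1\mathsf d+\kappa^2\mathcal T\mathsf d\big)+\mathcal O(\kappa^3).$$

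Substituting the second formula into the term $\partial_1\mathsf o$ of the first,

$$\kappa^{-2}\mathsf d=V^3a^{-2}\partial_1\Delta_\perp z+\mathcal T\mathcal O(\kappa)+\mathcal O(\kappa).$$

Now add $V$ times the first equation of (3.15) to the first component of the second:

$$\mathcal T(V\mathsf r+\mathsf j_1)+V\kappa^{-2}\mathsf d+\partial_1\Delta z+(\nabla\cdot\mathsf p)_1+VF_0+F_1=0.$$

Inserting the preceding expansions, we find

$$2V\mathcal T(z+\mathcal O(\kappa))+\partial_1(\Delta_az+2V^2Qz)+2V\sum m_jq_j=\mathcal O(\delta_1).$$

Since $\mathcal T=\partial_\tau-(2V)^{-1}\partial_1+O(\delta_1)\cdot\nabla$, this is (3.14). ∎

**Lemma 3.4.** *For every $\theta>0$ there are $A$ and $C_\theta$ such that, if (3.4) holds with $\delta_1$ sufficiently small,*

$$\int_0^\tau E_{\rm loc}\le\theta\int_0^\tau D+C_\theta\big(E(0)+\varrho^2\tau\big). \tag{3.16}$$

*Proof.* By (3.3) and (3.7),

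$$E_{\rm loc}\le C\|e^{-2\alpha|y|}z\|^2+C\kappa^2D,\qquad \|e^{-\alpha|y|}z\|_{H^1}^2\le CD.$$

Multiplication by $e^{-\alpha|y|}$ is compact from $H^1$ to $L^2$. Hence there are finitely many $f_i\in C_c^\infty$, independent of $A$, such that for small $\kappa$

$$E_{\rm loc}\le\frac\theta2D+\sum_i\langle z,f_i\rangle^2. \tag{3.17}$$

Fix $f=f_i$ and $\theta'>0$. By Proposition 2.2, $e^{s\mathcal M^*}f$ decays exponentially in $L^2_{-\alpha}$. Moreover, $C_c^\infty$ is a core for $\mathcal M^*$; see Appendix B. Cut this trajectory off at a late time $s_0$, interpolate it linearly on a fine grid, and approximate its interior nodal values by test functions in the graph norm. We obtain a Lipschitz curve $\varphi(s)$ in a finite-dimensional subspace of $C_c^\infty$ with

$$\varphi(0)=f,\qquad \varphi(s_0)=0,\qquad \int_0^{s_0}\|\partial_s\varphi-\mathcal M^*\varphi\|_{L^2_{-\alpha}}ds\le\theta'.$$

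We may use the same $s_0$ for all $i$. Choose $A$ so that all these curves, and the $p_j$, are supported in $\{y_1\le A\}$.

For almost every $\tau\ge s_0$, Lemma 3.3 gives

$$\langle z+h_1,f\rangle(\tau)=\int_0^{s_0}\big\{\langle z,\mathcal M^*\varphi-\partial_s\varphi\rangle-\langle h_1,\partial_s\varphi\rangle+\langle h_2,\varphi\rangle\big\}ds,$$

where $z,h_1,h_2$ on the right are evaluated at $\tau-s$. On $\{y_1\le A\}$, the $L^2_\alpha$ norm of $z$ is at most $CD^{1/2}$. Young's convolution inequality yields

$$\int_{s_0}^\tau\langle z,f\rangle^2\le(C\theta'+C_\varphi\delta_1)^2\int_0^\tau(D+\varrho^2).$$

On $[0,s_0]$, (3.11) and Gronwall's inequality give $E(\tau)\le C_{s_0}(E(0)+\varrho^2\tau)$. Choose $\theta'$, then $\delta_1$, and sum over $i$ in (3.17). ∎

**Proof of Theorem 2.1.** The constant multiplying the last integral in (3.12) is independent of $A$. We can therefore fix $\theta$ so small that (3.16) allows this integral to be absorbed. This fixes $A$ and $\delta_1$. Since $E(0)+\varrho^2\tau\le C\delta^2$, estimates (3.11), (3.12) and (3.16) give

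$$E(\tau)+\int_0^\tau(D+E_{\rm loc})\le C\delta^2. \tag{3.18}$$

To bound $\lambda$, let $H(W)=\int(\mathsf e+\frac12|\nabla\phi|^2+g(\phi))$. Direct expansion and (2.10) show that

$$H(W)-\int\mathcal E=H(S_\lambda)+\int\big\{U\cdot j+(T\log N+\Phi-\tfrac12|U|^2)r\big\}. \tag{3.19}$$

Identity (2.12) also holds for the reference state $(1,0,0)$, with zero source and the same right side. Subtracting, we see that the $t$-derivative of the left side of (3.19) is exactly $-\int\mathcal S$. By (3.13) and (3.18), the left side changes by at most $C\kappa\delta^2$.

The last integral in (3.19) is $O(\kappa\delta)$, because $\|(r,j)\|_{H^{-1}}\le C(\kappa E)^{1/2}$. Hence $|H(S_\lambda)-H(S_1)|\le C\kappa\delta$. On the other hand, (2.5) gives

$$\kappa^{-1}H(S_\lambda)=V^2\lambda^{1/2}\|Q\|^2+O(\kappa)\qquad\text{in }C^1_\lambda.$$

Therefore $|\lambda-1|\le C\delta$.

We have shown that $B\le C\delta^2$, which improves (3.4) if $\delta_0$ is small. By continuity, (3.1) and (3.4) hold up to time $t_*$. Estimates (2.14) and (2.15) follow from (3.1) and (3.18). ∎

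## 4. Proof of Theorem 2.2

For $T=0$, [19, Theorem 1] gives a unique local solution with $(n-1,u)\in C_t(H^3\times H^4)$. Its existence time is bounded below in terms of this norm and $\inf n>0$. For $T>0$ the same holds in $H^4\times H^4$, since (1.1) is symmetric hyperbolic up to the smoothing term $\nabla\phi$.

Define $\lambda$ and $X$ by (3.1), and put $M_s=|\!|\!|W-S|\!|\!|_s$. We work on a subinterval of $[0,\delta^{-1/6}]$, starting at zero, on which $M_4\le\delta^{1/4}$. There the solution is admissible if $\varepsilon$ is small.

Since $\varrho\le\delta^2$, Theorem 2.1 applies with $C\delta\varepsilon^{-1/4}$ in place of $\delta$. Together with (3.6) and interpolation, it gives

$$M_0+\|(R_0,R_1)\|_{H^4}\le C\delta,\qquad M_3\le C\delta^{1/4}M_4^{3/4}. \tag{4.1}$$

Elliptic regularity gives $\|\psi\|_{H^{k+2}}\le C\|r\|_{H^k}$ for $0\le k\le3$. Take $A=0$ and $\Theta=1+\Psi(y_1)$, so that $1\le\Theta\le2$. Define

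$$\mathcal E_4=\begin{cases}\frac12(|\nabla^4v|^2+T|\nabla^4\ell|^2),&T>0,\\[2pt] \frac12(|\nabla^4v|^2+|\nabla^3\ell|^2),&T=0.\end{cases}$$

**Lemma 4.1.** *For small $\varepsilon$,*

$$\frac d{dt}\int\Theta\mathcal E_4\le CM_4(M_3+M_4^2+\delta). \tag{4.2}$$

*Proof.* We differentiate (2.11); the computation is justified by mollification. The magnetic term cancels.

Write $u=U+v$ in the transport terms. In the commutators and on the right of (2.11), the top-order terms with a derivative on $U$ or $N$ contribute at most $C\kappa^3\int\chi\mathcal E_4$. All their other terms are bounded by the right side of (4.2). This follows from (4.1) and the commutator estimate [16]

$$\|[\nabla^k,f]h\|\le C\big(\|\nabla f\|_{L^\infty}\|h\|_{H^{k-1}}+\|f\|_{H^k}\|h\|_{L^\infty}\big).$$

It remains to treat the pressure and the electric field.

*The case $T>0$.* The electric field is of lower order, since $\|\nabla^5\psi\|\le CM_3$. The acoustic terms form the divergence of a flux bounded by $\sqrt T\,\mathcal E_4$.

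*The case $T=0$.* Let $\partial$ denote a derivative of order three. Two integrations by parts give

$$\int\Theta\big(\partial\ell\,\nabla\cdot\partial v+\nabla\partial v:\nabla^2\partial\psi\big)=\int\Theta\,\partial(\ell+\Delta\psi)\,\nabla\cdot\partial v+O(M_3M_4).$$

Since $\Delta\psi=e^\Phi(e^\psi-1)-N(e^\ell-1)$,

$$\partial(\ell+\Delta\psi)=(1-N)\partial\ell+O_{L^2}(M_3+M_4^2).$$

The new top-order contribution is thus at most $C\kappa^2\int\chi\mathcal E_4$.

In both cases, the terms not bounded by the right side of (4.2) add up to at most

$$-2\alpha\kappa\int\zeta^2\big(\dot X_1-|u|-\sqrt T\big)\mathcal E_4+C\kappa^2\int\chi\mathcal E_4.$$

This is nonpositive for small $\varepsilon$, because $\dot X_1\ge V>\sqrt T$, $|u|\le C\varepsilon^{1/4}$ and $\zeta^2\ge\chi/4$. ∎

**Proof of Theorem 2.2.** Let $Y=(\delta^2+\int\Theta\mathcal E_4)^{1/2}$. From $r=N(e^\ell-1)$ we get $M_4\le C(Y+M_3+M_4^2)$. Hence $M_4\le CY$ by (4.1). Lemma 4.1 and the bound $M_4\le\delta^{1/4}$ now imply

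$$Y'\le C\delta^{1/4}Y^{3/4},\qquad Y(0)\le C\delta.$$

Thus $M_4\le C\delta(1+t)^4\le C\delta^{1/3}$ for $t\le\delta^{-1/6}$. This improves the assumed bound, so the solution continues to time $\delta^{-1/6}$.

Finally, (2.5) and (2.14) give

$$|\!|\!|S_{\lambda(t)}(\cdot-X(t))-S_1(\cdot-c_1te_1)|\!|\!|_4\le C\delta(1+t),$$

which allows us to remove the modulation. ∎

## Appendix A. Proof of Propositions 2.1 and 2.3

**Proof of Proposition 2.1.**

*Step 1. Function spaces.* Let $\widehat f(k+ib)$ denote the Fourier transform of $e^{b\cdot y}f$. For small $\sigma,\beta>0$ and $s\ge0$, set

$$\|f\|_{\mathcal X^s}=\sup_{|b|\le\beta}\int\langle k\rangle^se^{\sigma|k|}|\widehat f(k+ib)|\,dk.$$

These spaces are Banach algebras, and $|\partial^\nu f|\le C_\nu e^{-\beta|y|}\|f\|_{\mathcal X^0}$ for every multi-index $\nu$.

The radial ground state is real analytic. At a large radius $r_0$, its Cauchy data are $O(e^{-r_0})$, so the radial ODE continues it to the complex disc $|r-r_0|\le1$ with the same bound. Thus $Q$ is holomorphic and exponentially decaying in a complex strip. It follows that $Q\in\mathcal X^s$ for all $s$ if $\sigma,\beta$ are small.

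The map $f\mapsto(1-\Delta_a)^{-1}(Qf)$ is compact on $\mathcal X^0$. Indeed, the image of the unit ball is bounded in $\mathcal X^2$ and is uniformly $O(e^{-2\beta|y|})$, so the Arzelà–Ascoli theorem applies to the Fourier transforms.

We restrict scalar functions to those invariant under the rotations by $\pi$ about the three coordinate axes. No nonzero element of $\ker L$ is invariant. By the Fredholm alternative, $L:\mathcal X^2\to\mathcal X^0$ is then invertible. The implicit function theorem extends $Q_\lambda$ holomorphically to complex $\lambda$ near $1$. By its equation, the extension takes values in $\mathcal X^4$.

*Step 2. Truncation.* For $\kappa\le\mu\ll1$, let $J$ be the Fourier multiplier with symbol

$$J(k)=\big(1+\exp(\sqrt{1+k\cdot k}-\mu/\kappa)\big)^{-1}.$$

At $k+ib$, with $|b|\le\beta$, the square root has real part in $[|k|,|k|+2]$ and imaginary part in $[-\beta,\beta]$. Hence

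$$|J|\le\min(1,e^{\mu/\kappa-|k|}),\qquad |1-J|\le\min(1,e^{|k|+2-\mu/\kappa}).$$

Therefore $\kappa\nabla J$ has norm $O(\mu)$ on $\mathcal X^s$ and norm $O(\kappa)$ from $\mathcal X^{s+1}$ to $\mathcal X^s$. Also,

$$|\partial^\nu(1-J)f|\le C_\nu e^{-\sigma\mu/(2\kappa)}e^{-\beta|y|}\|f\|_{\mathcal X^0}. \tag{A.1}$$

Let $c=c_\lambda$, and let $\rho$ lie in a fixed ball of $\mathcal X^s$, where $s=2$ or $3$. Define $\mathsf u,\varphi\in\mathcal X^s$ by

$$(1+\mathcal B)\mathsf u=c\rho e_1,\qquad \varphi=\kappa^{-2}\log(1+\kappa^2\rho+\kappa^4\Delta J^2\varphi), \tag{A.2}$$

where $\mathcal B=\kappa^2\rho+\frac{c\kappa}a\operatorname{curl}J$. For small $\mu$, these equations are solved by a Neumann series and a contraction. The solutions are holomorphic in $(\rho,\lambda)$.

We have $(1+\mathcal B)^{-1}=1-\mathcal B+\mathcal B^2-(1+\mathcal B)^{-1}\mathcal B^3$. Moreover, $e_1\cdot\operatorname{curl}(\rho e_1)=0$ and $e_1\cdot\operatorname{curl}^2(\rho e_1)=-\Delta_\perp\rho$. Hence, in $\mathcal X^0$,

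$$
\begin{aligned}
\mathsf u&=c\rho e_1+O(\kappa),\\
\kappa^{-2}(\mathsf u_1-c\rho)&=-c\rho^2-c^3a^{-2}\Delta_\perp J^2\rho+O(\epsilon_s),\\
\kappa^{-2}(\varphi-\rho)&=\Delta J^2\rho-\tfrac12\rho^2+O(\epsilon_s),
\end{aligned} \tag{A.3}
$$

where $\epsilon_2=\mu$ and $\epsilon_3=\kappa$. The last line uses $\|\varphi-\rho\|_{\mathcal X^2}=O(\epsilon_s)$. The constants are independent of $\mu$ and $\kappa$.

*Step 3. The Bernoulli equation.* Define

$$\mathcal G(\rho,\lambda)=\kappa^{-2}\Big\{c\mathsf u_1-\frac{\kappa^2}2\mathsf u\cdot\mathsf u-\frac T{\kappa^2}\log(1+\kappa^2\rho)-\varphi\Big\}-\Delta_a(1-J^2)\rho.$$

If $O$ is one of our rotations and $Oe_1=\pm e_1$, uniqueness in (A.2) gives $\mathsf u(Oy)=\pm O\mathsf u(y)$. So $\mathcal G$ preserves invariance. By (A.3),

$$\mathcal G=\lambda\rho-\Delta_a\rho-V^2\rho^2+\mathcal G_1(\rho,\lambda),$$

where $\|\mathcal G_1\|_{\mathcal X^0}\le C\mu$ on a fixed ball of $\mathcal X^2$ about $Q$, and $\|\mathcal G_1(Q_\lambda,\lambda)\|_{\mathcal X^0}\le C\kappa$.

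Cauchy's estimate makes $\mathcal G_1$ Lipschitz in $\rho$, with constant $C\mu$, on a smaller ball. Fix $\mu$ small. The contraction principle solves $\mathcal G=0$ with $\|\rho-Q_\lambda\|_{\mathcal X^2}\le C\kappa$. The solution is holomorphic in $\lambda$ and real for real $\lambda$.

Set $(U,\Phi)=\kappa^2(\mathsf u,\varphi)(\kappa x)$ and $N=e^\Phi-\Delta\Phi$. In the variable $y$,

$$N=1+\kappa^2\rho-\kappa^4\Delta(1-J^2)\varphi.$$

By (A.1), the first two equations of (2.3) hold with errors $O(e^{-\sigma\mu/(2\kappa)}e^{-\beta|y|})$, together with all their derivatives. Identity (2.4) and the divergence of the first equation give the asserted errors in (1.1), with $\gamma_0=\sigma\mu/4$. Derivatives in $\lambda$ are bounded by Cauchy's estimate. ∎

**Proof of Proposition 2.3.** For smooth solutions, (2.10) and (2.11) give

$$\partial_t\mathcal E_i+\nabla\cdot\big(U\mathcal E_i+\tfrac12n|v|^2v+Tn\ell v\big)=-nv\otimes v:\nabla U-nv\cdot(\nabla\psi+R_1)-TrR_0/N. \tag{A.4}$$

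The difference

$$\mathcal E_i-\mathsf e=-nu\cdot U+n(\tfrac12|U|^2-T\log N)+T(N-1)$$

is affine in $(n,nu)$, with smooth coefficients. Its evolution is therefore computed from the weak mass and momentum equations alone. Thus (A.4) holds for admissible solutions once the right side of (2.12) is added to its right side.

Next, differentiate the Poisson equation in (2.10) in time and multiply by $\psi$. This gives

$$\partial_t\big(\tfrac12|\nabla\psi|^2+e^\Phi g(\psi)\big)-\nabla\cdot(\psi\nabla\psi_t)=\psi r_t-\Phi_te^\Phi(e^\psi-1-\psi).$$

Substitute $r_t=-\nabla\cdot(nv+rU)-R_0$ and add (A.4) to obtain (2.12). Since $\int\Theta(\mathcal E-\mathsf e)$ is continuous in time, (2.13) follows from (2.8). ∎

## Appendix B. The linearized ZKE

We prove Proposition 2.2. After rescaling $y_\perp$, $Q$ and time, it suffices to study $\mathcal L=\partial_1L$, where $L=1-\Delta-2Q$ and $0<Q\le Ce^{-|y|}$.

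On $L^2_\alpha$, the symbol of $\mathcal L_0=\partial_1(1-\Delta)$ has real part

$$-\alpha(1-\alpha^2+3k_1^2+|k_\perp|^2). \tag{B.1}$$

First-order operators with bounded coefficients thus have relative bound zero with respect to $\mathcal L_0$ and its adjoint. In particular, $C_c^\infty$ is a core for $\mathcal L$, $\mathcal L^*$ and their bounded perturbations.

The semigroup $e^{s\mathcal L_0}$ decays exponentially. For $s>0$, the operator $z\mapsto e^{s\mathcal L_0}\partial_1(Qz)$ is compact, with norm $O(s^{-1/2})$. By Duhamel's formula, $\mathcal L$ generates a semigroup and $e^{s\mathcal L}-e^{s\mathcal L_0}$ is compact.

Hence $e^{s\mathcal L}$ is quasi-compact. By [8, Section V.3], the spectrum of $\mathcal L$ in the closed right half-plane consists of finitely many eigenvalues of finite algebraic multiplicity. The semigroup decays exponentially on the complementary spectral subspace.

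Suppose $\mathcal Lz=i\omega z$, with $z\in L^2_\alpha$ and $\operatorname{Im}\omega\le0$. Put $f=2Qz$. Then

$$P\widehat z=k_1\widehat f,\qquad P(k)=k_1(1+k\cdot k)-\omega. \tag{B.2}$$

By (B.1), $P$ has no zeros with $k_\perp$ real and $0<\operatorname{Im}k_1<1$. The decay of $Q$ lets us shift the contour, so $z\in L^2_{\alpha'}$ for every $0<\alpha'<1$.

**Lemma B.1.** *If $\omega\in\mathbb R\setminus\{0\}$, then $z=0$.*

The proof uses continuation along the complex dispersion surface, in the spirit of Kuchment and Vainberg [17], and an estimate of Agmon type [1].

*Proof.* Let $\Sigma=\{P=0\}\subset\mathbb C^3$. On $\Sigma$ we have $k_1\ne0$ and

$$\nabla P=(\omega/k_1)e_1+2k_1k.$$

This gradient could vanish only if $k_\perp=0$ and $3k_1^2=-1$, which is incompatible with real $\omega$. So $\Sigma$ is a complex manifold.

Let $\mathbb B$ be the open unit ball of $\mathbb R^3$, and let $\Omega$ be the interior of the convex set $\{b:e^{b\cdot y}z\in L^2\}$. We say that $k$ lies *over* $\operatorname{Im}k$. The function $\widehat f$ is holomorphic over $\mathbb B$ and over $\Omega+\mathbb B$.

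*Step 1. Division.* Let $O$ be an open ball in one of these two sets, containing some $b$ with $e^{b\cdot y}z\in L^2$. We claim that if $\widehat f$ vanishes on $\Sigma$ over $O$, then $O\subset\Omega$.

The quotient $G=\widehat f/P$ is holomorphic over $O$. As a polynomial in $k_2$, $P$ has degree two and leading coefficient $k_1$. By Jensen's formula, the mean of $\log|P|$ on a circle of radius $r$ in this variable is at least $\log(|k_1|r^2)$. Subharmonicity of $\log|G|$ then gives

$$r^2|k_1G(k)|\le\frac1{2\pi}\int_0^{2\pi}|\widehat f(k+re^{i\vartheta}e_2)|\,d\vartheta.$$

So $k_1G$ is square integrable on each slice $\operatorname{Im}k=b\in O$, locally uniformly in $b$. The Paley–Wiener theorem and (B.2) prove the claim.

*Step 2. The real points.* For real $k_\perp$, the only root of $P$ in $|\operatorname{Im}k_1|<1$ is a simple real root $\xi(k_\perp)$, with the sign of $\omega$. By Plancherel's theorem,

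$$(2\pi)^3\int2Q|z|^2=\int_{\operatorname{Im}k=\alpha e_1}\frac{k_1\widehat f(k)\overline{\widehat f(\bar k)}}{P(k)}\,dk.$$

The left side is real. The complex conjugate of the right side is the same integral over $\operatorname{Im}k=-\alpha e_1$. Subtracting and taking residues, we get

$$\int_{\mathbb R^2}\frac{\xi\,|\widehat f(\xi,k_\perp)|^2}{1+3\xi^2+|k_\perp|^2}\,dk_\perp=0.$$

Thus $\widehat f$ vanishes at the real points of $\Sigma$. Near such a point $\Sigma$ is a holomorphic graph over $k_\perp$, so $\widehat f$ vanishes on a neighbourhood of it in $\Sigma$.

*Step 3. We have $\mathbb B\subset\Omega$.* We first show that $|\operatorname{Im}k|$ has no critical point on $\Sigma$ with value in $(0,1]$.

Suppose $k=k'+i\sigma\theta$ is critical, with $k'$ real, $|\theta|=1$ and $\sigma>0$. Then $\nabla P(k)\in\mathbb C\theta$. Denoting projection onto $\theta^\perp$ by $\flat$, we get

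$$\omega e_1^\flat+2k_1^2(k')^\flat=0.$$

If $\theta\ne\pm e_1$, then $k'\ne0$ and $k_1^2$ is real. There are three cases.

* If $\theta=\pm e_1$, then $k_\perp=0$. The equation $P=0$ gives $\sigma^2=1+3(k_1')^2$ with $k_1'\ne0$.
* If $\theta\ne\pm e_1$ and $k_1$ is imaginary, then $1+k\cdot k=\omega/k_1$ is imaginary. So $\sigma^2=1+|k'|^2$.
* If $k_1$ is real, then $\theta_1=0$ and $\omega=-2k_1^3$. So $\sigma^2=1+|k'|^2+2k_1^2$.

In every case $\sigma>1$.

Let $\Gamma$ be a connected component of the part of $\Sigma$ over $\mathbb B$. Take a sequence minimizing $|\operatorname{Im}k|$ on $\Gamma$. If it has a bounded subsequence, the minimum is attained, necessarily at a real point.

Otherwise $|\operatorname{Re}k_\perp|\to\infty$ along the sequence, and $k_1=O(|k_\perp|^{-2})$. By Rouché's theorem, $k_1$ is the only root in the unit disc. Shrink $\operatorname{Im}k_\perp$ to zero and follow this root. Far enough along the sequence, the resulting path stays over $\mathbb B$ and ends at a real point.

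Thus every $\Gamma$ contains a real point. By Step 2, $\widehat f=0$ on $\Gamma$, and Step 1 gives $\mathbb B\subset\Omega$.

*Step 4. The set $\Omega$ contains the rays in the directions $\theta=(1/2,\pm\sqrt3/2,0)$.* Suppose such a ray leaves $\Omega$ at $s\theta$, where $s\ge1$. We show that each $k\in\Sigma$ over $s\theta$ is a limit of points of $\Sigma$ over $\Omega$. For $s=1$, this follows from the absence of critical points in Step 3.

Let $s>1$, and suppose that $\nabla P(k)$ is a complex multiple of a real vector. Since $\nabla_\perp P=2k_1(k_2,k_3)$, with $k_3$ real and $k_2$ nonreal, we must have $k_3=0$. Put

$$p=k_1\pm k_2/\sqrt3,\qquad q=k_1\mp k_2/\sqrt3.$$

Then $\operatorname{Im}p=s$, $q$ is real, and on $k_3=0$,

$$2P=p^3+p+q^3+q-2\omega.$$

The ratio $(3p^2+1)/(3q^2+1)$ is real, so $p=is$. Now $\operatorname{Im}P=0$ forces $s=1$, a contradiction. Hence $\operatorname{Im}:\Sigma\to\mathbb R^3$ is a submersion at $k$, which proves the assertion.

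By (B.2), $\widehat f$ vanishes on $\Sigma$ over $\Omega$. It therefore vanishes on $\Sigma$ near every point over $s\theta$. The part of $\Sigma$ over a small closed ball about $s\theta$ is compact, because $|k_1|$ is bounded below there. So $\widehat f$ vanishes on $\Sigma$ over a smaller ball. Step 1 gives $s\theta\in\Omega$, a contradiction.

*Step 5. Conclusion.* By convexity, $z_s=e^{sy_1}z\in L^2$ for every $s\ge2$. Write $\mathrm D=-i\nabla$, $P_s(k)=P(k+ise_1)$ and $h=(\mathrm D_1+is)^{-1}z_s$. Then $P_s(\mathrm D)h=2Qz_s$. We claim that

$$\|\langle y\rangle^{-1}(\partial_jP_s)(\mathrm D)h\|\le C\|\langle y\rangle Qz_s\|,\qquad j=1,2,3, \tag{B.3}$$

with $C$ independent of $s$.

Take the Fourier transform in the variables other than $y_j$, and write $\partial_jP_s/P_s=\sum_i(k_j-\xi_i)^{-1}$, with at most three roots $\xi_i$. Then $(\partial_jP_s)(\mathrm D)h$ is a sum of $L^2$ solutions of $(\mathrm D_j-\xi_i)h_i=2Qz_s$. Integrating from the appropriate end of the line bounds $\|h_i\|_{L^\infty_{y_j}}$ by the $L^1_{y_j}$ norm of the right side. The Cauchy–Schwarz inequality and Plancherel's theorem give (B.3).

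For real $k$ and $\xi=k_1+is$,

$$|\nabla P_s|=\big|(1+3\xi^2+|k_\perp|^2,\ 2\xi k_\perp)\big|\ge c(s^2+|k|^2).$$

Thus the multipliers $\mu_j=\xi\,\overline{\partial_jP_s}/|\nabla P_s|^2$ satisfy $|\mu_j|+|\nabla\mu_j|\le C/s$. They have norm $O(1/s)$ on $L^2(\langle y\rangle^{-2}dy)$. Since $z_s=\sum_j\mu_j(\mathrm D)(\partial_jP_s)(\mathrm D)h$, estimate (B.3) gives

$$\|\langle y\rangle^{-1}z_s\|\le\frac Cs\|\langle y\rangle^{-1}z_s\|.$$

Taking $s$ large, we conclude that $z=0$. ∎

**Proof of Proposition 2.2.** Suppose first that $\operatorname{Im}\omega<0$ in (B.2). Then the contour can be shifted to the real axis, and $z\in H^2$. Pairing the eigenvalue equation with $Lz$ and with $Q$ gives $\langle Lz,z\rangle=0$ and $\langle z,Q\rangle=0$.

By (2.2) and the Morse index of $L$, its quadratic form is nonnegative on $Q^\perp$ and vanishes there only on $\ker L$. Hence $Lz=0$, and so $z=0$. Together with Lemma B.1, this shows that zero is the only eigenvalue in the closed right half-plane.

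We compute its generalized eigenspace. Since $\partial_1$ is injective on $L^2_\alpha$, the equation $\mathcal Lz=0$ gives $z=(1-\Delta)^{-1}(2Qz)\in H^2$. Thus $\ker\mathcal L=\operatorname{span}(q_1,q_2,q_3)$.

If $\mathcal Lz=b_1q_1+h$, with $h=b_2q_2+b_3q_3$, then $Lz=b_1Q-\int_{y_1}^\infty h$. Pairing with $h$ gives

$$\int\Big(\int h\,dy_1\Big)^2dy_\perp=0.$$

It suffices to consider real $z$, and we get $b_2=b_3=0$. Since $\mathcal Lq_0=-q_1$, it follows that $\ker\mathcal L^2=\operatorname{span}(q_0,\dots,q_3)$.

If $\mathcal Lz=\sum_{j=0}^3b_jq_j$, pairing with $Q$ and using (2.2) gives $b_0=0$. So $\ker\mathcal L^3=\ker\mathcal L^2$.

The spectral projection at zero is therefore $P_0=\sum_{j=0}^3\langle\cdot,p_j^0\rangle q_j$, with real $p_j^0\in L^2_{-\alpha}$. Return to the original variables. The operator $(2V)^{-1}\partial_1L-P_0$ has only the eigenvalue $-1$ on the range of $P_0$, so it generates an exponentially decaying semigroup. This property survives small bounded perturbations. We may thus replace each $p_j^0$ by a nearby $p_j\in C_c^\infty$. ∎

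## References

1. S. Agmon, Spectral properties of Schrödinger operators and scattering theory, *Ann. Scuola Norm. Sup. Pisa* 2 (1975).
2. J. Bae, S. Cuccagna and M. Maeda, Conditional asymptotic stability of solitary waves of the Euler–Poisson system on the line, arXiv:2603.05334.
3. J. Bae and D. Kawagoe, Nonexistence of multi-dimensional solitary waves for the Euler–Poisson system, arXiv:2308.03410.
4. J. Bae and B. Kwon, Linear stability of solitary waves for the isothermal Euler–Poisson system, *Arch. Ration. Mech. Anal.* 243 (2022).
5. A. de Bouard, Stability and instability of some nonlinear dispersive solitary waves in higher dimension, *Proc. Roy. Soc. Edinburgh A* 126 (1996).
6. R. Côte, C. Muñoz, D. Pilod and G. Simpson, Asymptotic stability of high-dimensional Zakharov–Kuznetsov solitons, *Arch. Ration. Mech. Anal.* 220 (2016).
7. C. Dafermos, The second law of thermodynamics and stability, *Arch. Ration. Mech. Anal.* 70 (1979).
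8. K.-J. Engel and R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.
9. L. Ertzbischoff, C. Jurja and K. Widmayer, Global dynamics in the 3D pressureless Euler–Poisson system for ions, arXiv:2606.19177.
10. L. G. Farah, J. Holmer, S. Roudenko and K. Yang, Asymptotic stability of solitary waves of the 3D quadratic Zakharov–Kuznetsov equation, *Amer. J. Math.* 145 (2023).
11. G. Friesecke and R. Pego, Solitary waves on FPU lattices I–IV, *Nonlinearity* 12 (1999), 15 (2002), 17 (2004).
12. Y. Guo and B. Pausader, Global smooth ion dynamics in the Euler–Poisson system, *Comm. Math. Phys.* 303 (2011).
13. Y. Guo and X. Pu, KdV limit of the Euler–Poisson system, *Arch. Ration. Mech. Anal.* 211 (2014).
14. D. Han-Kwan, From Vlasov–Poisson to Korteweg–de Vries and Zakharov–Kuznetsov, *Comm. Math. Phys.* 324 (2013).
15. M. Haragus and A. Scheel, Linear stability and instability of ion-acoustic plasma solitary waves, *Physica D* 170 (2002).
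16. T. Kato and G. Ponce, Commutator estimates and the Euler and Navier–Stokes equations, *Comm. Pure Appl. Math.* 41 (1988).
17. P. Kuchment and B. Vainberg, On absence of embedded eigenvalues for Schrödinger operators with perturbed periodic potentials, *Comm. Partial Differential Equations* 25 (2000).
18. M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$, *Arch. Ration. Mech. Anal.* 105 (1989).
19. D. Lannes, F. Linares and J.-C. Saut, The Cauchy problem for the Euler–Poisson system and derivation of the Zakharov–Kuznetsov equation, in *Studies in Phase Space Analysis with Applications to PDEs*, Birkhäuser, 2013; arXiv:1205.5080.
20. E. Lombardi, *Oscillatory Integrals and Phenomena Beyond All Algebraic Orders*, Lecture Notes in Math. 1741, Springer, 2000.
21. Y. Martel and F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, *Arch. Ration. Mech. Anal.* 157 (2001).
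22. T. Mizumachi, Asymptotic stability of lattice solitons in the energy space, *Comm. Math. Phys.* 288 (2009).
23. T. Mizumachi, R. Pego and J. R. Quintero, Asymptotic stability of solitary waves in the Benney–Luke model of water waves, arXiv:1202.0450.
24. R. Pego and M. Weinstein, Asymptotic stability of solitary waves, *Comm. Math. Phys.* 164 (1994).
25. X. Pu, Dispersive limit of the Euler–Poisson system in higher dimensions, *SIAM J. Math. Anal.* 45 (2013); arXiv:1204.5435.
26. F. Rousset and C. Sun, Transverse asymptotic stability of line solitary waves for the ionic Euler–Poisson system, arXiv:2507.23572.
27. M. Weinstein, Modulational stability of ground states of nonlinear Schrödinger equations, *SIAM J. Math. Anal.* 16 (1985).
28. V. E. Zakharov and E. A. Kuznetsov, Three-dimensional solitons, *Sov. Phys. JETP* 39 (1974).
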